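# Disjoint wave data determine generic closed manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the wave equation on a closed manifold, with sources in an open set $S$ and receivers in a possibly disjoint open set $R$. For a residual set of smooth coefficients, containing all real-analytic ones, we prove that these data determine the manifold, the metric and the lower order terms among all smooth competitors. This holds for every $S$ and $R$, with no control, convexity or spectral assumption. Data on a finite time interval determine the whole region allowed by finite propagation speed. We also show that, for a known metric in dimension at least two, geometric control alone determines all smooth lower order terms.

## 1. Introduction

A *system* consists of a closed connected smooth manifold $M$ of dimension $n\ge2$, a Riemannian metric $g$, a real 1-form $A$ and a real function $q$. Put $L=(d+iA)^*(d+iA)+q$. For nonempty open sets $S,R\subset M$ and $T>0$, the source-to-solution map is
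$$\Lambda^T_{S,R}f=u|_{(0,T)\times R},\qquad f\in C_c^\infty((0,T)\times S),$$
where $(\partial_t^2+L)u=f$ and $u$ has zero initial data. The *disjoint data problem* asks whether this map determines the system when $S$ and $R$ are far apart.

### Previous results

If $S\cap R\neq\emptyset$, uniqueness follows from the boundary control method of Belishev and Kurylev [3, 5] and Tataru's theorem [19]; see [9] for the metric and [17] for lower order terms. For disjoint sets the data no longer give the norms of waves. The known results compensate for this with an observability assumption.

* Lassas and Oksanen [16] recovered the metric in the boundary version of the problem, under exact controllability or a Hassell–Tao condition. Lassas, Nursultanov, Oksanen and Ylinen [15] treated closed manifolds whose normalized eigenfunctions satisfy $\|\varphi\|_{L^2(S)}\ge c$.
* The strongest result for the metric is due to Ylinen [20], with $T=\infty$ and $A=0$, $q=0$. He proves uniqueness among all closed manifolds if normalized eigenfunctions with eigenvalue $\lambda$ have norm at least $ce^{-C\lambda^\vartheta}$ on both $S$ and $R$, for some $\vartheta<1/2$, or satisfy a more general bound of Ingham type. He also proves uniqueness when the geometry is known on a connected open set meeting $S$ and $R$. Finally, he shows that uniqueness **fails** in general, by constructing nonisometric manifolds with the same data.
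* Lower order terms have been recovered when the metric is known, under exact controllability and a second geometric hypothesis [13, 14]; see also [8]. In the work of Lassas, Liu, Saksala, Shedlock and Zhao [14], the second hypothesis is a condition (A2) on distances to $R$. The authors suggest that it may be removable.

These results leave open whether uniqueness or nonuniqueness is the typical situation when $S$ and $R$ are small. We show that uniqueness is typical.

### Results

Consider two systems, indexed by $i=1,2$, with distances $d_i$ and nonempty open sets $S_i,R_i$. Write $S=S_1$ and $R=R_1$. The systems have *the same data up to time $T$* if there are diffeomorphisms $\phi_S:S\to S_2$ and $\phi_R:R\to R_2$ with
$$\phi_R^*\Lambda^T_{S_2,R_2}=\Lambda^T_{S,R}\,\phi_S^*.$$
The coefficients are not assumed known on $S$ or $R$.

An *isomorphism* on an open set $U\subset M_1$ is a pair $\alpha=(\Phi,\kappa)$ of $C^2$ maps, with $\Phi:U\to M_2$ injective and $\kappa:U\to\mathbb C$ of modulus one, such that
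$$g_1=\Phi^*g_2,\qquad A_1=\Phi^*A_2+i\kappa^{-1}d\kappa,\qquad q_1=\Phi^*q_2. \tag{1}$$
It is smooth when the coefficients are. Define
$$E_i=\{p\in M_i:\ d_i(p,S_i)+d_i(p,R_i)<T\}.$$
Let $\mathcal P(M)$ be the space of smooth triples $(g,A,q)$ on $M$, with the $C^\infty$ topology. "Analytic" means real-analytic for some analytic structure compatible with the smooth one.

**Theorem A.** *For every $M_1$ there is a dense $G_\delta$ set $\mathcal U\subset\mathcal P(M_1)$, containing every analytic triple, with the following property. Let system 1 have coefficients in $\mathcal U$, and let system 2 be any smooth system. Suppose that, for some $S,R,T$, they have the same data up to time $T$.*

*Then there is an isomorphism of $E_1$ onto $E_2$ that equals $(\phi_S,1)$ on $S\cap E_1$ and $(\phi_R,1)$ on $R\cap E_1$. If $T\ge2\operatorname{diam}M_1$, it is an isomorphism of $M_1$ onto $M_2$.*

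The region is optimal: by finite propagation speed, changing $q_1$ outside $\overline{E_1}$ does not change the data.

The set $\mathcal U$ restricts to a dense $G_\delta$ in any subfamily of $\mathcal P(M_1)$ in which analytic triples are dense. Thus Theorem A applies to generic metrics with $A=0$, $q=0$, and to generic $(A,q)$ on any fixed analytic Riemannian manifold. It also applies to the round sphere with two small caps, where the eigenfunction bounds of [15, 20] fail.

With a longer observation time, analyticity along one geodesic is enough.

**Theorem B.** *Let two smooth systems have the same data up to time $T$. Suppose the coefficients of system 1 are analytic near one geodesic from $R$ to $S$, of length $\ell$, and $T>\ell+2\operatorname{diam}M_1$. Then there is an isomorphism of $M_1$ onto $M_2$ extending $(\phi_S,1)$ and $(\phi_R,1)$.*

The next result removes (A2) from the main theorem of [14].

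**Theorem C.** *Let two smooth systems share $(M,g)$, $S$ and $R$. Let $T>\operatorname{diam}M$, and suppose every geodesic segment of length $T$ meets $R$. If the two maps $\Lambda^{2T}_{S,R}$ coincide, then $q_1=q_2$ and $A_1=A_2+i\kappa^{-1}d\kappa$, where $\kappa$ is smooth, $|\kappa|=1$, and $\kappa=1$ on $S\cup R$.*

An example in Section 8 shows that "analytic" cannot be replaced by "Gevrey" in Theorems A and B, and that Theorem C fails for $n=1$. We do not classify the exceptional systems.

### Method

Suppose the two systems agree on a region and first differ at a point of its boundary. The difference of their waves then contains a reflected front. Conservation of energy and equality of the data allow us to realize this front by a free wave of system 1 that vanishes on $S$ at any one prescribed time (Lemma 3). In an analytic medium, however, a front can be traced backwards along its ray, and we arrange for this ray to reach $S$. This gives a contradiction.

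The argument needs only finite smoothness of system 2. That provides the compactness needed to pass from analytic to generic coefficients.

The use of analytic wave front sets for layer stripping is familiar from the support theorems of Boman and Quinto [6]. Lemma 2 is a form of the boundary control method, close to its algebraic version in [4].

## 2. Preliminaries

In Sections 2–5, system 1 is smooth and system 2 is only assumed to have $C^{6,1}$ coefficients. A *wave* is a solution of $(\partial_t^2+L)u=0$. Functions on open subsets are extended by zero. We write $C_i(t)=\cos(t\sqrt{L_i})$, so that
$$2C_i(t)C_i(s)=C_i(t+s)+C_i(t-s). \tag{2}$$
By Duhamel's formula, having the same data up to time $T$ means
$$\phi_R^*C_2(t)f=C_1(t)\phi_S^*f\quad\text{on }R,\qquad f\in C_c^\infty(S_2),\ |t|<T. \tag{3}$$

**Shifting the potential.** For $k\in\mathbb R$, the function $\cos(t\sqrt{\omega^2+k})-\cos(t\omega)$ of $\omega$ is even, entire of exponential type at most $|t|$, and square integrable on $\mathbb R$. By the Paley–Wiener theorem it is a superposition of the functions $\cos(s\omega)$ with $|s|\le|t|$. Hence identities of the form (3) are unaffected by adding the same constant to $q_1$ and $q_2$. When convenient we assume $L_1,L_2\ge1$.

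Besides finite propagation speed, we use two classical facts.

**(UC) Unique continuation.** *Let $N$ be a manifold without boundary, not necessarily complete, with $C^{6,1}$ coefficients. If a wave $u\in C(\mathbb R;L^2_{\rm loc}(N))$ vanishes on $(-\tau,\tau)\times O$, with $O$ open, then it vanishes where $|t|+d_N(p,O)<\tau$.*

This is the usual global form of Tataru's theorem on unique continuation across noncharacteristic hypersurfaces [19]; see also [12]. Tataru's theorem requires only $C^1$ principal coefficients, and mollification in time reduces the statement to $H^2_{\rm loc}$ solutions.

Completeness is not needed. Along an arc from $O$ to $p$, choose coordinates $(s,w)$ such that, on the arc $\{w=0\}$, the covector $ds$ is unit and orthogonal to the $dw^j$. Then continue across the level sets of $s+(1-\varepsilon)\sqrt{t^2+\varepsilon^2}+K|w|^2$ in $\{s\geq0\}$. For large $K$ these stay close to the arc and are noncharacteristic.

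On a closed manifold, (UC) and finite speed give, by duality,
$$\overline{\operatorname{span}}\{C(t)f:\ |t|<\tau,\ f\in L^2(O)\}=L^2(\{d(\cdot,O)<\tau\}). \tag{4}$$
In particular, for open sets $U,V$,
$$1_UC(t)1_V=0\ \text{ for all }|t|<\tau\quad\Longleftrightarrow\quad d(U,V)\ge\tau. \tag{5}$$

**(AP) Analytic propagation of fronts.** *Let $v$ be a distributional wave on $\mathbb R\times M_1$. Let $h$ be smooth and real near $p$, and put $t_0=h(p)$. Suppose that $(t_0,p)\in\operatorname{supp}v$, and that $t\ge h$ on $\operatorname{supp}v$ near this point. If the coefficients are analytic near the geodesic $c(s)=\exp_p(-s\nabla h(p))$, $0\le s\le b$, then $(t_0-b,c(b))\in\operatorname{supp}v$.*

Indeed, the covector $dt-dh$ at $(t_0,p)$ lies in the analytic wave front set $WF_A(v)$ by [11, Theorem 8.5.6]. It is characteristic by [11, Theorem 8.6.1], so $|\nabla h(p)|=1$. For operators of real principal type with analytic coefficients, the analytic wave front set of a solution is invariant under the bicharacteristic flow [10, 18]. All three statements are local.

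## 3. The manifold of local isomorphisms

For an isomorphism $\alpha=(\Phi,\kappa)$ on $U$, put
$$\alpha^*u=\kappa\,(u\circ\Phi),\qquad \alpha_*f=(\bar\kappa f)\circ\Phi^{-1}.$$
Then $\alpha_*:L^2(U)\to L^2(M_2)$ is an isometry with adjoint $\alpha^*$. Conditions (1) are equivalent to $L_1\alpha^*=\alpha^*L_2$. They imply
$$\nabla d\Phi=0,\qquad d\kappa=i\kappa(\Phi^*A_2-A_1). \tag{6}$$
Consequently, on a connected set $\alpha$ is determined by $(\Phi,d\Phi,\kappa)$ at one point.

Let $\mathcal G$ be the space of germs $\alpha_p$ of isomorphisms, with the sheaf topology. It is Hausdorff by the last remark. The maps
$$\pi_1(\alpha_p)=p,\qquad \pi_2(\alpha_p)=\Phi(p)$$
are local homeomorphisms, so a lift of a path through either one is determined by its initial point. Give $\mathcal G$ the smooth structure and the coefficients pulled back by $\pi_1$. Both $\pi_i$ are then local isometries. Let $d_{\mathcal G}$ be the path distance, which is infinite between different components.

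Say that $\alpha$ on $U$ and $\beta$ on $V$ *agree up to time $\tau$* if
$$\langle C_2(t)\alpha_*f,\beta_*f'\rangle=\langle C_1(t)f,f'\rangle,\qquad f\in L^2(U),\ f'\in L^2(V),\ |t|<\tau. \tag{7}$$
For $x,y\in\mathcal G$, let $\theta(x,y)\in[0,\infty]$ be the supremum of the times up to which some representatives of $x$ and $y$ agree. By self-adjointness, $\theta$ is symmetric.

**Lemma 1.**

(a) *If $x,x'$ lie in the same component of $\mathcal G$, then $\theta(x',y)\ge\theta(x,y)-d_{\mathcal G}(x,x')$.*

(b) *If $d_i(\pi_ix,\pi_iy)<\theta(x,y)$ for one $i$, then $d_1(\pi_1x,\pi_1y)=d_2(\pi_2x,\pi_2y)$.*

(c) *If $\theta(x,y)>0$ and $\pi_ix=\pi_iy$ for one $i$, then $x=y$.*

*Proof.* Let $\tau<\theta(x,y)$, and take representatives $\alpha,\beta$ satisfying (7).

(a) Regard $\kappa$ as a function on $\mathcal G$. For $f'\in L^2(V)$, the function
$$\kappa\,\pi_2^*C_2(t)\beta_*f'-\pi_1^*C_1(t)f'$$
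is a wave on $\mathbb R\times\mathcal G$. It vanishes for $|t|<\tau$ on a neighbourhood of $x$ independent of $f'$. Apply (UC).

(b) Apply (5) in both systems and shrink $U$ and $V$.

(c) By (b), $\pi_1x=\pi_1y$, so we may take $U=V$. At $t=0$, (7) gives $\langle\alpha_*f,\beta_*f\rangle=\|f\|^2$. Hence $\alpha_*f=\beta_*f$ for all $f$, and $\alpha=\beta$. ∎

**Lemma 2.** *If $0<2\rho<\theta(x,x)$, then $x$ is the germ of an isomorphism of the ball $B_1=B(\pi_1x,\rho)$ onto the ball $B_2=B(\pi_2x,\rho)$.*

*Proof.* Fix $\rho'$ with $\rho<\rho'<\theta(x,x)/2$. Take a representative $\alpha$ that agrees with itself up to time $2\rho'$, defined on a ball $\omega$ about $\pi_1x$ of radius less than $\min(\rho,\rho'-\rho)$. Identify $\omega$ with its image.

By (2) and (7), the rule
$$JC_1(t)f=C_2(t)\alpha_*f,\qquad f\in L^2(\omega),\ |t|<\rho',$$
defines a unitary map between the closed spans of these vectors. Apply (4) to small balls about $p\in\omega$. It shows that $J$ maps $L^2(\{d_1(p,\cdot)<a\})$ onto $L^2(\{d_2(p,\cdot)<a\})$ for every $a\le\rho'$. Therefore $J$ restricts to a unitary map $L^2(B_1)\to L^2(B_2)$ that intertwines multiplication by $d_1(p,\cdot)$ and by $d_2(p,\cdot)$.

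The functions $d_i(p,\cdot)$, $p\in\omega$, separate the points of $M_i$. Indeed, suppose they agree at $p'$ and $p''$, where we may assume $p'\ne\pi_ix$. Choose $p\in\omega\setminus\{\pi_ix\}$ on a minimizing geodesic from $\pi_ix$ to $p'$. Following this geodesic to $p$, and then a minimizing geodesic to $p''$, gives a minimizing path. It has no corner, so $p''=p'$.

By the Stone–Weierstrass theorem, conjugation by $J$ is thus a $*$-isomorphism $C(\overline{B_1})\to C(\overline{B_2})$. It is induced by a homeomorphism $\Psi:\overline{B_2}\to\overline{B_1}$, which preserves the distance to the centre. With $m=J1$ we get
$$Jv=m\,(v\circ\Psi),\qquad v\in C(\overline{B_1}).$$

By (2) and (4), $JC_1(s)v=C_2(s)Jv$ for $v\in L^2(B_1)$ and $|s|<\rho'-\rho$. For $v\in C_c^\infty(B_1)$, differentiating twice at $s=0$ gives $Jv\in\operatorname{Dom}L_2$ and $L_2Jv=JL_1v$. Iteration and elliptic regularity give $Jv\in C^2$. Hence $m\in C^2(B_2)$, and $\Psi$ is $C^2$ where $m\ne0$.

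On that set, the second order terms of $L_2J=JL_1$ show that $\Psi$ is a local isometry. Since $J$ is unitary, $|m|=1$ there. By connectedness, $|m|=1$ on all of $B_2$. So $(\Psi^{-1},\bar m\circ\Psi^{-1})$ is an isomorphism of $B_1$ onto $B_2$. It extends $\alpha$ because $J=\alpha_*$ on $L^2(\omega)$. ∎

Lemma 2 gives a **continuation criterion**. Let $c:[0,a]\to M_i$ be a path, and let $x(s)$ be a lift of $c|_{[0,a)}$. Then
$$\liminf_{s\uparrow a}\theta(x(s),x(s))>0\quad\Longrightarrow\quad\text{the lift extends to }[0,a]. \tag{8}$$
Indeed, for $s$ near $a$ the rest of the path lies in a ball over which Lemma 2 provides a section of $\pi_i$ through $x(s)$.

## 4. Continuation along an analytic geodesic

In this section $L_1,L_2\ge1$.

**Lemma 3 (two snapshots).** *Let $\alpha$ on $U$ and $\beta$ on $V$ agree up to time $\tau$, and let $|t_0-t_1|<\tau$. For every finite energy wave $w_2$ on $M_2$ there is a wave $w_1\in C(\mathbb R;L^2)\cap C^1(\mathbb R;H^{-1})$ on $M_1$ such that*
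$$w_1=\alpha^*w_2\ \text{ near }\{t_0\}\times U,\qquad w_1=\beta^*w_2\ \text{ near }\{t_1\}\times V.$$

*Proof.* Let $\mathcal H_i\cong H^1\times L^2$ be the Hilbert space of finite energy waves on $M_i$, with the conserved norm
$$\|u\|_{\mathcal H_i}^2=\langle L_iu,u\rangle+\|\partial_tu\|^2.$$
For $F=(F^0,F^1)\in C_c^\infty(U)^2$, let $a_1F$ and $a_2F$ be the waves with Cauchy data $F$ and $\alpha_*F$ at time $t_0$. For $G\in C_c^\infty(V)^2$, define $b_1G$ and $b_2G$ in the same way, using $\beta$ and $t_1$.

Energy is local, so $\|a_1F\|=\|a_2F\|$ and $\|b_1G\|=\|b_2G\|$. By (7) and its time integral, $\alpha^*b_2G=b_1G$ on $U$ for $|t-t_1|<\tau$. Evaluating the energy product at time $t_0$, we obtain
$$(a_2F,b_2G)_{\mathcal H_2}=\langle L_1F^0,\alpha^*b_2G\rangle+\langle F^1,\partial_t\alpha^*b_2G\rangle=(a_1F,b_1G)_{\mathcal H_1}.$$
Therefore
$$\|a_1F+b_1G\|_{\mathcal H_1}=\|a_2F+b_2G\|_{\mathcal H_2}. \tag{9}$$

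The conserved pairing $[u,w]=\langle\partial_tu,w\rangle-\langle u,\partial_tw\rangle$ identifies the dual of $\mathcal H_1$ with the waves having data in $L^2\times H^{-1}$. By (9), the functional
$$a_1F+b_1G\longmapsto[a_2F+b_2G,\,w_2]$$
is well defined and bounded. By the Hahn–Banach theorem it equals $[\,\cdot\,,w_1]$ for such a wave $w_1$.

Taking $G=0$ shows that $w_1$ and $\alpha^*w_2$ have the same Cauchy data on $\{t_0\}\times U$. Taking $F=0$ does the same for $w_1$ and $\beta^*w_2$ on $\{t_1\}\times V$. Local uniqueness for the Cauchy problem finishes the proof. ∎

**Proposition 4.** *Let $x,y\in\mathcal G$, and let $\gamma:[0,\ell]\to M_1$ be a unit speed geodesic from $\pi_1x$ to $\pi_1y$, with $\ell<\theta(x,y)$. Suppose system 1 is analytic on an open set $\mathcal A$ containing $\gamma$. Then $\gamma$ lifts to a path in $\mathcal G$ from $x$ to $y$.*

*Proof.* Let $\rho_0>0$ be less than the injectivity radii of both manifolds, and put $a=\min(\ell,\rho_0/2)$. It suffices to lift $\gamma|_{[0,a]}$ starting at $x$. Indeed, the endpoint $x'$ then satisfies $\theta(x',y)>\ell-a$ by Lemma 1(a), and we can repeat the argument. After finitely many steps all of $\gamma$ is lifted, and the lift ends at $y$ by Lemma 1(c).

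Suppose that $\gamma|_{[0,a]}$ does not lift. Fix $\tau\in(\ell,\theta(x,y))$ and a representative $\beta$ of $y$, on a set $V$, that agrees with a representative of $x$ up to time $\tau$. Prolong $\gamma$ within $\mathcal A$ to a length $\ell'\in(\ell,\tau)$ with $\gamma(\ell')\in V$.

**Step 1: a first contact point.** Use normal coordinates at $\pi_1x$ and $\pi_2x$, matched by the differential of the germ $x$. Both systems are then defined on the same coordinate ball of radius $\rho_0$.

Let $D$ be the set of points in this ball whose radial segment in $M_1$ lifts starting at $x$. This is the part of the domain of the exponential map of $\mathcal G$ at $x$ that lies in the ball. So $D$ is open and contains $0$, and the endpoints of the lifts define an isomorphism $\alpha=(\Phi,\kappa)$ on $D$. In our coordinates $\Phi$ is the identity, since $\pi_2$ maps geodesics to geodesics. By assumption, $\gamma(a)\notin D$.

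Slide a closed coordinate ball of small radius $\delta$ along the segment from $0$ to $\gamma(a)$ until it first meets the complement of $D$, at a point $z$. Let $\Omega\subset D$ be its interior at that moment. The union of the open balls swept out is convex, contains $0$, and does not contain $z$. A hyperplane supporting this union at $z$ is tangent to $\partial\Omega$ and has $0$ strictly on the side of $\Omega$. Hence the radial geodesic $\tilde\gamma$ through $z$ leaves $\Omega$ transversally at $z$.

Since $D$ is a neighbourhood of $0$, we have $z/|z|\to\dot\gamma(0)$ as $\delta\to0$. Fix $\delta$ so small that
$$\tilde\gamma([0,\ell'])\subset\mathcal A,\qquad\tilde\gamma(\ell')\in V,\qquad b:=\ell'-|z|>0.$$
Let $y'$ be the germ of $\beta$ at $\tilde\gamma(\ell')$. Then $\theta(x,y')\ge\tau$.

We regard $\overline\Omega$ as a subset of both manifolds. The two metrics agree on it; let $d_\Omega$ be its intrinsic distance. Then $d_\Omega\ge d_1,d_2$, and $d_{\mathcal G}(\alpha_p,\alpha_{p'})\le d_\Omega(p,p')$ for $p,p'\in\Omega$.

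**Step 2: a reflected ray.** Let $e$ be the unit tangent of $\tilde\gamma$ at $z$, let $\nu$ be the outer unit normal of $\Omega$ there, and put $e'=e-2\langle e,\nu\rangle\nu$. For small $\varepsilon>0$ set
$$p_0=\exp_z(-\varepsilon e),\qquad p_1=\exp_z(\varepsilon e').$$
Both segments lie in $\Omega\cup\{z\}$, so they are geodesics of both metrics. We claim that, for small $\varepsilon$ and $i=1,2$, the function
$$\partial\Omega\ni\zeta\longmapsto d_i(p_0,\zeta)+d_i(\zeta,p_1) \tag{10}$$
has $z$ as its unique minimum point, with value $2\varepsilon$.

Only points within distance $3\varepsilon$ of $z$ can compete. Dilate $g_i$-normal coordinates at $z$ by $1/\varepsilon$. As $\varepsilon\to0$, the hypersurface $\partial\Omega$ converges to $\nu^\perp$, and (10) divided by $\varepsilon$ converges to $|X+e|+|X-e|$ on $\nu^\perp$. Both convergences hold in $C^2$ on bounded sets. Since $e\notin\nu^\perp$, the limit has a unique, nondegenerate minimum at $0$. By the law of reflection, $z$ is a critical point of (10) for every $\varepsilon$. The claim follows.

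Fix such an $\varepsilon$, with $\varepsilon<|z|$ and $5\varepsilon<\tau-\ell'$. By Lemma 1(a),
$$\theta(\alpha_{p_j},y')\ge\tau-|z|-\varepsilon>b+4\varepsilon,\qquad j=0,1.$$
Choose neighbourhoods $U_j\subset\Omega$ of $p_j$ and $V'\subset V$ of $\tilde\gamma(\ell')$ such that
$$\alpha|_{U_j}\text{ and }\beta|_{V'}\text{ agree up to time }b+4\varepsilon,\qquad j=0,1. \tag{11}$$

**Step 3: the earliest reflection.** Define
$$\psi(p)=\min_{i=1,2}\ \min_{\zeta\in\partial\Omega}\big(d_i(p,\zeta)+d_i(\zeta,p_1)\big).$$
Let $X$ denote normal coordinates at $p_0$, and let $e_0$ be the unit tangent of $\tilde\gamma$ at $p_0$. By Step 2, the minimizing points $\zeta$ tend to $z$ as $p\to p_0$, and
$$d_i(p,\zeta)+d_i(\zeta,p_1)\ge2\varepsilon+d_i(p,\zeta)-d_i(p_0,\zeta).$$
Consequently
$$\psi(X)\ge2\varepsilon-\langle e_0,X\rangle-o(|X|). \tag{12}$$

Let $\eta$ be so small that $B(p_1,\eta)\subset U_1$. For $f\in C_c^\infty(B(p_1,\eta))$ put
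$$u=\alpha^*C_2(t)\alpha_*f-C_1(t)f\quad\text{on }\mathbb R\times\Omega.$$
This is a wave, even in $t$, with zero Cauchy data at $t=0$. We claim that
$$u(t,p)=0\quad\text{for }|t|<\psi(p)-\eta. \tag{13}$$
For such $t\ge0$, consider the backward cone $\{(t',p'):0\le t'\le t-d_\Omega(p,p')\}$. If $(t',\zeta)$ lies in this cone and $\zeta\in\partial\Omega$, then $t'<d_i(\zeta,p_1)-\eta$ for both $i$. By finite speed, both terms of $u$ vanish near $(t',\zeta)$. The energy estimate in the cone therefore has no contribution from $\partial\Omega$, and (13) follows.

**Step 4: there is no front near the reflected ray.** Choose a neighbourhood $\mathcal N$ of $(2\varepsilon,p_0,e_0)$ in $\mathbb R\times TM_1$ such that every $(t_0,p,\xi)\in\mathcal N$ has these properties:

* $0<t_0<3\varepsilon$ and $p\in U_0$;
* the geodesic $\exp_p(s\xi)$, $0\le s\le b+\varepsilon$, lies in $\mathcal A$ and ends in $V'$.

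This choice does not depend on $f$ or $\eta$. We show that the following situation is impossible:
$$\begin{gathered}(t_0,p)\in\operatorname{supp}u,\qquad t\ge h\ \text{ on }\operatorname{supp}u\text{ near }(t_0,p),\\ h\text{ smooth},\qquad h(p)=t_0,\qquad(t_0,p,-\nabla h(p))\in\mathcal N.\end{gathered} \tag{14}$$

Suppose (14) holds, and put $t_1=t_0-b-\varepsilon$. Both $|t_0-t_1|$ and $|t_1|$ are less than $b+4\varepsilon$. By (11) with $j=0$, Lemma 3 applies on $U_0$ and $V'$ to the wave $w_2=C_2(t)\alpha_*f$. Let $w_1$ be the resulting wave, and set
$$v=w_1-C_1(t)f.$$
This is a wave on all of $\mathbb R\times M_1$. Near $\{t_0\}\times U_0$ it equals $u$. Near $\{t_1\}\times V'$ it equals $\beta^*C_2(t)\alpha_*f-C_1(t)f$, which vanishes by (11) with $j=1$.

But (AP), applied to $v$ at $(t_0,p)$, gives a point of $\operatorname{supp}v$ in $\{t_1\}\times V'$. This contradiction excludes (14).

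**Step 5: a gain in time.** On $|X|\le\varrho$ define
$$h_c(X)=2\varepsilon+c-\langle e_0,X\rangle-\mu|X|^2/\varrho.$$
Choose first $\mu>0$ and then $\varrho>0$ so small that, for $|X|\le\varrho$ and $|c|\le\mu\varrho$,
$$(h_c(X),X,-\nabla h_c(X))\in\mathcal N,\qquad \psi(X)\ge2\varepsilon-\langle e_0,X\rangle-\mu\varrho/4.$$
The second condition can be met by (12). Now fix $\eta\le\mu\varrho/4$. By (13), on the set $K=\operatorname{supp}u\cap\{t\ge0,\ |X|\le\varrho\}$ we have
$$t-h_0(X)\ge\mu|X|^2/\varrho-\mu\varrho/2. \tag{15}$$

Suppose $t-h_0$ takes a value less than $\mu\varrho/2$ on $K$. It then attains its minimum $c$ on $K$. By (15), $|c|\le\mu\varrho/2$ and the minimum point has $|X|<\varrho$. At that point $t=h_c(X)>0$. So (14) holds with $h=h_c$, which is impossible.

Hence $t\ge h_0(X)+\mu\varrho/2$ on $K$. It follows that $u=0$ for $|t|<2\varepsilon+\mu\varrho/4$ on a neighbourhood of $p_0$ independent of $f$. In other words,
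$$\theta(\alpha_{p_0},\alpha_{p_1})\ge2\varepsilon+\mu\varrho/4.$$

Finally, let $p\in\Omega$ tend to $z$ along $\tilde\gamma$. Applying Lemma 1(a) in both variables gives
$$\theta(\alpha_p,\alpha_p)\ge2\varepsilon+\mu\varrho/4-d_\Omega(p,p_0)-d_\Omega(p,p_1)\longrightarrow\mu\varrho/4>0.$$
By (8), the radial lift extends to $z$. Thus $z\in D$, contradicting the choice of $z$. ∎

## 5. From analytic to generic coefficients

Say that system 1 has *property* (T) if, for every $C^{6,1}$ system 2 and all $x,y\in\mathcal G$,
$$\theta(x,x)\ge\theta(x,y)-d_1(\pi_1x,\pi_1y). \tag{T}$$
Informally, the waves transmitted between two places determine the waves returning to one of them.

**Proposition 5.** *There is a dense $G_\delta$ set $\mathcal U\subset\mathcal P(M_1)$ that contains all analytic triples and whose elements have property* (T).

*Proof.* There are countably many closed $n$-manifolds up to diffeomorphism. Fix a smooth reference metric on each. Fix also a countable base of the topology of $M_1$ and, for each basic set $U$, a countable $L^2$-dense subset of $C_c^\infty(U)$.

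Consider the countably many choices of a manifold $M_2$, an integer $N\ge1$, basic sets $U,V$, rationals $0<\sigma<\tau$, and functions $f,f'$ from the chosen subset of $C_c^\infty(U)$. For each choice, let $\mathcal F\subset\mathcal P(M_1)$ consist of the triples for which there exist coefficients on $M_2$, and isomorphisms $\alpha$ on $U$ and $\beta$ on $V$, such that:

1. the coefficients on $M_2$ have $C^{6,1}$ norm at most $N$, and $g_2$ is at least $1/N$ times the reference metric;
2. $\alpha$ and $\beta$ each carry $d_1$ to $d_2$, and they agree up to time $\tau$;
3. $\sigma+\sup_{U\times V}d_1\le\tau-1/N$;
4. $|\langle C_2(\sigma)\alpha_*f,\alpha_*f'\rangle-\langle C_1(\sigma)f,f'\rangle|\ge1/N$.

Let $\mathcal U$ be the complement of the union of these sets.

*Each $\mathcal F$ is closed.* Take a convergent sequence in $\mathcal F$. Along a subsequence, the associated coefficients on $M_2$ converge in $C^6$ to coefficients satisfying condition 1. By (1) and (6), the isomorphisms are locally bounded in $C^3$. A further subsequence converges locally in $C^2$. The limits satisfy (1) and preserve distances, so they are isomorphisms. Push-forwards of test functions converge in $L^2$, since they converge weakly and their norms converge.

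After conjugation by the square roots of the volume densities, the operators on each $M_i$ act in a fixed Hilbert space. They are uniformly bounded below and converge on the common core $C^\infty(M_i)$. Hence they converge in the strong resolvent sense, and $C_i(t)$ converges strongly for each $t$. So conditions 2–4 pass to the limit.

*No analytic triple lies in $\mathcal F$.* Suppose one does. Let $p,p'\in U$, and let $y$ be a germ of $\beta$. By conditions 2 and 3, $\theta(\alpha_{p'},y)\ge\tau>d_1(p',\pi_1y)$. Proposition 4 lifts a minimizing geodesic, so $d_{\mathcal G}(\alpha_{p'},y)\le d_1(p',\pi_1y)$. By Lemma 1(a),
$$\theta(\alpha_p,\alpha_{p'})\ge\theta(\alpha_p,y)-d_{\mathcal G}(y,\alpha_{p'})\ge\tau-\sup_{U\times V}d_1>\sigma.$$
This holds for all $p,p'\in U$. A partition of unity shows that the left side of condition 4 is zero, a contradiction.

Analytic triples are dense, by Whitney's theorem on compatible analytic structures and the Grauert–Morrey embedding theorem. Thus $\mathcal U$ is a dense $G_\delta$.

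*Elements of $\mathcal U$ have property* (T). Suppose (T) fails for some $x,y$. Choose $\sigma'>\theta(x,x)$ and a rational $\tau<\theta(x,y)$ with $\sigma'+d_1(\pi_1x,\pi_1y)<\tau$. On sufficiently small basic neighbourhoods $U,V$, representatives $\alpha,\beta$ of $x,y$ satisfy condition 2, and $\sigma'+\sup_{U\times V}d_1<\tau$.

The isomorphism $\alpha$ does not agree with itself up to time $\sigma'$. By continuity and density, the left side of condition 4 is nonzero for some rational $\sigma\in(0,\sigma')$ and some admissible $f,f'$. For large $N$ all four conditions hold, so the triple is not in $\mathcal U$. ∎

## 6. Proofs of Theorems A and B

Assume (3), and put $R'=R\cap E_1$ and $S'=S\cap E_1$. Thus $R'=\{r\in R:d_1(r,S)<T\}$, and similarly for $S'$. By (5),
$$\min(d_1(r,s),T)=\min(d_2(\phi_Rr,\phi_Ss),T),\qquad r\in R,\ s\in S. \tag{16}$$

We first show that $(\phi_R,1)$ is an isomorphism on $R'$, and $(\phi_S,1)$ on $S'$. On each of $R$ and $S$, let $P$ be $L_1$ minus the pull-back of $L_2$ by the corresponding diffeomorphism. Differentiating (3) twice in time gives, for $f\in C_c^\infty(S)$ and $|t|<T$,
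$$PC_1(t)f=0\quad\text{and}\quad C_1(t)Pf=0\qquad\text{on }R.$$
If $f\in C_c^\infty(S')$, the second identity and (UC) give $Pf=0$. If $f'\in C_c^\infty(R')$, the first identity and (4) give $P^*f'=0$. Hence $P=0$ on $S'$ and on $R'$.

Write $\hat r,\hat s\in\mathcal G$ for the germs of these isomorphisms at $r\in R'$ and $s\in S'$, and $\hat R,\hat S$ for the sets of these germs. By (3),
$$\theta(\hat r,\hat s)\ge T. \tag{17}$$

**Proof of Theorem A.** Take $\mathcal U$ from Proposition 5. Let $c:[0,\ell]\to M_i$ be a piecewise smooth unit speed path from $R_i$ to $S_i$, with $\ell<T$ and $i\in\{1,2\}$. By (16), its endpoints are $\pi_i\hat r$ and $\pi_i\hat s$ for some $r\in R'$ and $s\in S'$.

Let $x(a)$ be the maximal lift of $c$ starting at $\hat r$. By (17) and Lemma 1(a),
$$\theta(x(a),\hat s)\ge T-a>\ell-a\ge d_i(\pi_ix(a),\pi_i\hat s).$$
Lemma 1(b) gives $d_1(\pi_1x(a),s)\le\ell-a$. Property (T) now yields
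$$\theta(x(a),x(a))\ge T-\ell>0.$$
By (8) the whole path lifts, and by Lemma 1(c) the lift ends at $\hat s$.

The set $E_i$ is the union of such paths. It follows that the open set
$$\mathcal E=\{x\in\mathcal G:\ d_{\mathcal G}(x,\hat R)+d_{\mathcal G}(x,\hat S)<T\}$$
contains $\hat R\cup\hat S$, and that $\pi_i(\mathcal E)=E_i$ for both $i$.

If $x,y\in\mathcal E$, then at least one of the numbers
$$d_{\mathcal G}(x,\hat R)+d_{\mathcal G}(y,\hat S),\qquad d_{\mathcal G}(y,\hat R)+d_{\mathcal G}(x,\hat S)$$
is less than $T$. By (17) and Lemma 1(a), $\theta(x,y)>0$. By Lemma 1(c), both $\pi_i$ are injective on $\mathcal E$. Hence $\mathcal E$ is the set of germs of an isomorphism of $E_1$ onto $E_2$ with the required restrictions.

If $T\ge2\operatorname{diam}M_1$, then $E_1=M_1$, because every point is at distance less than $\operatorname{diam}M_1$ from any nonempty open set. Then $E_2$ is open and compact, so $E_2=M_2$. ∎

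**Proof of Theorem B.** Here $R'=R$ and $S'=S$. Let the geodesic run from $r$ to $s$. By (17) and Proposition 4, it lifts to a path from $\hat r$ to $\hat s$. Therefore
$$\theta(\hat r,\hat r)\ge T-\ell>2\operatorname{diam}M_1.$$
By Lemma 2, $\hat r$ is the germ of an isomorphism $\alpha$ defined on all of $M_1$. Its image is open and compact, hence equals $M_2$. Uniqueness of lifts gives $\alpha_s=\hat s$.

For any $s'\in S$ we have $\theta(\alpha_{s'},\hat s')\ge T-d_1(r,s')>0$, so $\alpha_{s'}=\hat s'$ by Lemma 1(c). The same argument, starting from $\alpha_s=\hat s$, applies on $R$. ∎

## 7. Proof of Theorem C

Assume $L_i\ge1$. Geometric control gives the observability inequality
$$\|v\|_{L^2(M)}^2\le K\int_0^T\|C_2(t)v\|^2_{L^2(R)}\,dt; \tag{18}$$
see [2] and [14, Section 2].

**An intertwining operator.** Consider finite sums $v_i=\sum_jC_i(t_j)f_j$, with $|t_j|<T$ and $f_j\in L^2(S)$. By (2) and the equality of the data, $C_1(t)v_1=C_2(t)v_2$ on $R$ for $|t|\le T$. By (4) and (18), the map $v_1\mapsto v_2$ extends to a bounded operator $W$ on $L^2(M)$. It satisfies
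$$1_RW=1_R,\qquad W1_S=1_S.$$
The sums with $|t_j|<\operatorname{diam}M$ are already dense, so $WC_1(s)=C_2(s)W$ for small $s$. Thus $W$ maps each eigenspace of $L_1$ into the eigenspace of $L_2$ with the same eigenvalue. It therefore intertwines functions of $L_1$ and $L_2$, and it is bounded on every Sobolev space.

**$W$ is pseudodifferential.** By compactness there is $0\le\chi\in C_c^\infty(R)$ with positive integral along every geodesic segment of length $T$. Put
$$G_j=\int_0^Te^{-it\sqrt{L_2}}\,\chi\,e^{it\sqrt{L_j}}\,dt.$$
The two wave groups are Fourier integral operators with the same canonical relation. Hence each $G_j$ is a classical pseudodifferential operator of order zero, and $G_2$ is elliptic by Egorov's theorem. Since $\chi W=\chi$, we have $G_2W=G_1$. Applying a parametrix of $G_2$, and using the Sobolev bounds on $W$, shows that $W$ is classical of order zero.

**Its kernel is one-sided.** Fix $r\in R$, and suppose $v=0$ on $B(r,a)$. For small $\delta$ and $|t|<a-\delta$, the wave $C_2(t)Wv=WC_1(t)v$ vanishes on $B(r,\delta)$. By (UC), $Wv=0$ on $B(r,a)$. Thus the Schwartz kernel of $W$ vanishes on
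$$\{(p,p'):\ d(p',r)>d(p,r)\}. \tag{19}$$

**Lemma 6.** *Let $B$ be a classical pseudodifferential operator of order $k\in\{0,-1\}$ whose kernel vanishes on* (19). *Suppose its principal symbol $b$ is even or odd in $\xi$. Then $b$ is independent of $\xi$ if $k=0$, and $b=0$ if $k=-1$.*

*Proof.* By continuity it suffices to consider points $p\ne r$ outside the cut locus of $r$. Since $n+k\ge1$, the function $b(p,\cdot)$ is locally integrable. Its inverse Fourier transform $\check b$ is smooth away from $0$ and is the leading term of the kernel:
$$\check b(Z)=\lim_{\varepsilon\downarrow0}\varepsilon^{n+k}B(p,\exp_p(-\varepsilon Z)),\qquad Z\ne0.$$
By the support assumption, $\check b$ vanishes on an open half-space. By parity it vanishes on the opposite one, and by continuity it vanishes away from $0$. So $b(p,\cdot)$ is a polynomial, and homogeneity gives the claim. ∎

Let $w$ be the principal symbol of $W$, and let $\mathcal X$ be the geodesic vector field on $S^*M$. The identity $[L_2,W]=W(L_1-L_2)$ gives
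$$\mathcal Xw=i\langle A_1-A_2,\xi\rangle w,\qquad w=1\text{ over }R.$$
Every geodesic meets $R$, so this problem has a unique solution, and $|w|=1$. The function $w(p,-\xi)$ solves the same problem. Hence $w$ is even, and by Lemma 6 it depends only on $p$.

Put $\kappa=\bar w$. The transport equation says that $A_1=A_2+i\kappa^{-1}d\kappa$. The identities $1_RW=1_R$ and $W1_S=1_S$ give $\kappa=1$ on $R\cup S$.

Now $B=\kappa W-I$ has order $-1$, and its kernel vanishes on (19). Since $\kappa L_2\kappa^{-1}=L_1+q_2-q_1$, we have $[L_1,B]=(q_1-q_2)(I+B)$. So the principal symbol $b$ of $B$ satisfies
$$-2i\,\mathcal Xb=q_1-q_2,\qquad b=0\text{ over }R.$$
The function $-b(p,-\xi)$ solves the same problem, so $b$ is odd. Lemma 6 gives $b=0$, and therefore $q_1=q_2$. ∎

## 8. Sharpness

The following example uses the reflection symmetry of one-dimensional transmission. Related constructions by separation of variables appear in [7, 20].

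On the flat torus $(\mathbb R/2\pi\mathbb Z)^n$, $n\ge1$, fix $0<a<\pi/2$ and let
$$S=\{|x_1|<a\},\qquad R=\{|x_1-\pi|<a\}.$$
Let $Q$ be a smooth, real, even, $2\pi$-periodic function that vanishes on $(-a,a)\cup(\pi-a,\pi+a)$, with $Q(\pi-\cdot)\ne Q$. Take $A_1=A_2=0$ and
$$q_1=Q(x_1),\qquad q_2=Q(\pi-x_1).$$
These two systems have the same source-to-solution map for all times.

To see this, use Fourier series in $x_2,\dots,x_n$ to reduce to $n=1$. Splitting into even and odd functions reduces further to the Neumann and Dirichlet problems on $[0,\pi]$. For large $k$, and $0\le x<a$ and $\pi-a<y\le\pi$, the Green function of $-\partial_x^2+Q+k^2$ has the form
$$c(k)\,\varphi(x)\,\varphi(\pi-y),$$
where $\varphi(x)=\cosh kx$ or $\sinh kx$, respectively. This expression is invariant under $(x,y)\mapsto(\pi-y,\pi-x)$, the substitution that turns the Green function of $Q$ into that of $Q(\pi-\cdot)$. So the resolvents agree between $S$ and $R$. By meromorphic continuation the spectral projections agree there too, and hence so do the wave propagators.

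An isometry that is the identity on $S$ is the identity, while $q_1\ne q_2$. Thus the conclusions of Theorems A and B fail for this pair. The function $Q$ can be chosen arbitrarily small and in any Gevrey class of order greater than one. So analyticity cannot be weakened to Gevrey regularity, and the set of triples satisfying the conclusion of Theorem A need not be open.

For $n=1$, the set $R$ satisfies the geometric control condition. Theorem C therefore requires $n\ge2$.

## References

1. J. Rauch, M. Taylor, *Exponential decay of solutions to hyperbolic equations in bounded domains*, Indiana Univ. Math. J. 24 (1974).
2. C. Bardos, G. Lebeau, J. Rauch, *Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary*, SIAM J. Control Optim. 30 (1992). For closed manifolds see also [1].
3. M. I. Belishev, *An approach to multidimensional inverse problems for the wave equation*, Dokl. Akad. Nauk SSSR 297 (1987).
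4. M. I. Belishev, M. N. Demchenko, *Elements of noncommutative geometry in inverse problems on manifolds*, J. Geom. Phys. 78 (2014).
5. M. I. Belishev, Y. V. Kurylev, *To the reconstruction of a Riemannian manifold via its spectral data (BC-method)*, Comm. Partial Differential Equations 17 (1992).
6. J. Boman, E. T. Quinto, *Support theorems for real-analytic Radon transforms*, Duke Math. J. 55 (1987).
7. T. Daudé, N. Kamran, F. Nicoleau, *Non-uniqueness results for the anisotropic Calderón problem with data measured on disjoint sets*, Ann. Inst. Fourier 69 (2019).
8. A. Feizmohammadi, K. Krupchyk, *Inverse spectral problems with sparse data and applications to passive imaging on manifolds*, arXiv:2507.22723.
9. T. Helin, M. Lassas, L. Oksanen, T. Saksala, *Correlation based passive imaging with a white noise source*, J. Math. Pures Appl. 116 (2018).
10. L. Hörmander, *Uniqueness theorems and wave front sets for solutions of linear differential equations with analytic coefficients*, Comm. Pure Appl. Math. 24 (1971).
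11. L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, 2nd ed., Springer, 1990.
12. A. Katchalov, Y. Kurylev, M. Lassas, *Inverse Boundary Spectral Problems*, Chapman & Hall/CRC, 2001.
13. Y. Kian, Y. Kurylev, M. Lassas, L. Oksanen, *Unique recovery of lower order coefficients for hyperbolic equations from data on disjoint sets*, J. Differential Equations 267 (2019).
14. M. Lassas, B. Liu, T. Saksala, A. Shedlock, Z. Zhao, *A hyperbolic inverse problem for lower order terms on a closed manifold with disjoint data*, arXiv:2509.19008.
15. M. Lassas, M. Nursultanov, L. Oksanen, L. Ylinen, *Disjoint data inverse problem on manifolds with quantum chaos bounds*, arXiv:2303.13342.
16. M. Lassas, L. Oksanen, *Inverse problem for the Riemannian wave equation with Dirichlet data and Neumann data on disjoint sets*, Duke Math. J. 163 (2014).
17. T. Saksala, A. Shedlock, *An inverse problem for symmetric hyperbolic partial differential operators on complete Riemannian manifolds*, arXiv:2503.14676.
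18. J. Sjöstrand, *Singularités analytiques microlocales*, Astérisque 95 (1982).
19. D. Tataru, *Unique continuation for solutions to PDE's; between Hörmander's theorem and Holmgren's theorem*, Comm. Partial Differential Equations 20 (1995); *Unique continuation for operators with partially analytic coefficients*, J. Math. Pures Appl. 78 (1999).
20. L. Ylinen, *Uniqueness and nonuniqueness in the disjoint data inverse problem: a sharp spectral threshold*, arXiv:2610.00871.
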